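# ULAM'S CONJECTURE AND STOCHASTIC STABILITY — A POLYNOMIAL COUNTEREXAMPLE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ulam conjectured in 1960 that an invariant density of an interval map is the limit of the stationary densities of his finite Markov chain approximations. We disprove this with a real polynomial of degree nine. The map is topologically exact, all its periodic orbits repel, and it preserves an ergodic probability measure that is equivalent to Lebesgue measure and has positive Lyapunov exponent. Nevertheless, along a sequence of uniform partitions, Ulam's approximations converge to the point mass at a repelling fixed point.

The stationary measures for centred, uniform, additive noise behave in the same way, so the map is not stochastically stable either. The construction steers one critical orbit so that it forms a trap, and a second one so that it feeds the trap only when noise is present.

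## 1. Definitions, statements and related results

**1.1. Introduction.** Let $f$ map a compact interval $I$ to itself, and divide $I$ into $n$ cells $C_i$ of equal length. A stationary probability vector of the matrix
$$\big(\,|C_i\cap f^{-1}C_j|\,/\,|C_i|\,\big)_{i,j}$$
defines a step density on $I$. We call the corresponding measure an *Ulam measure of order $n$*. Equivalently, it is stationary for the Markov chain that sends $x$ to a uniformly distributed point of the cell containing $f(x)$.

**Conjecture** (Ulam, [Ula60, §VI.4]). *If $f$ has an invariant density, then these step densities converge to it in $L^1$ as $n\to\infty$.*

A second chain, *additive noise of level $\varepsilon$*, sends $x$ to a uniformly distributed point of $[f(x)-\varepsilon,f(x)+\varepsilon]$. An invariant measure is *stochastically stable* if the stationary measures of this chain converge weak\* to it as $\varepsilon\to0$. The idea that observable invariant measures are zero-noise limits goes back to Kolmogorov; see [Kif88].

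When there are several attractors, either chain may leak from one into another. The substantial question concerns a map that is *topologically exact*, meaning that every subinterval has an iterate equal to $I$, and that has an ergodic, almost everywhere positive invariant density. We show that both kinds of convergence can fail even then, and for a polynomial.

Put $P(x)=9x^8-8x^9$, and let $x_*$ be the negative solution of $P(x)=1$. Let $\Omega$ be the family
$$f(x)=v_0+(v_1-v_0)P(x),\qquad 1<v_0<9/8,\quad x_*<v_1<0 .$$
The critical points are $0$ and $1$, of orders $\ell_0=8$ and $\ell_1=2$, with values $v_0$ and $v_1$. Each $f\in\Omega$ has negative Schwarzian derivative and maps $[x_*,9/8]$ onto $I_f=[v_1,v_0]$. Ulam measures will be taken on $I_f$, and additive noise on $[x_*,9/8]$. The decreasing lap $[0,1]$ contains one fixed point $\beta=\beta_f$.

Let $\mathcal M$ be the set of $f\in\Omega$ that are topologically exact on $I_f$, and for which the orbits of both critical values land on $\beta$ without meeting a critical point. Each $f\in\mathcal M$ has an ergodic invariant density $\rho_f$, positive almost everywhere on $I_f$, with Lyapunov exponent $\chi(f)=\int\log|f'|\,\rho_f>0$. This is classical, and also follows from Section 4.

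**1.2. Theorems and corollaries.**

**Theorem A.** *There exist $f\in\Omega$ and integers $n_k\to\infty$ such that*

(i) *$f$ is topologically exact on $I_f$, and all periodic orbits in $I_f$ are repelling;*

(ii) *$f$ preserves an ergodic probability measure $\mu$, equivalent to Lebesgue measure on $I_f$, with positive Lyapunov exponent;*

(iii) *any sequence of Ulam measures of orders $n_k$ converges weak\* to the point mass at $\beta_f$;*

(iv) *so does any sequence of stationary measures for additive noise of levels $|I_f|/n_k$.*

*The set $\mathcal M$ is nonempty, and each of its elements is a limit of such maps.*

**Corollary 1.** *Ulam's conjecture is false, even for topologically exact polynomials and even with weak\* convergence in place of $L^1$ convergence.*

**Corollary 2.** *An ergodic measure that is equivalent to Lebesgue measure and has positive exponent need not be stochastically stable, even for a topologically exact polynomial.*

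Theorem A follows by a category argument from a perturbation result.

**Theorem B.** *For each $f\in\mathcal M$ there are $g_k\in\mathcal M$ and integers $n_k\to\infty$ such that*

(i) *$g_k\to f$, $\rho_{g_k}\to\rho_f$ in $L^1$, and $\chi(g_k)\to\chi(f)$;*

(ii) *if $\pi_k$ is an Ulam measure of order $n_k$ for $g_k$, or a stationary measure for $g_k$ with additive noise of level $|I_{g_k}|/n_k$, then $\pi_k$ converges weak\* to the point mass at $\beta_f$.*

*Remark* 1. The mechanism is as follows. The perturbed map has a trap of size $\delta$ at the critical point $1$. An orbit caught there makes about $\delta^{-2/5}$ long loops, spent mostly near $\beta$. Without noise, orbits are caught too rarely for this to matter. The orbit of $0$ narrowly misses the trap, and the fold at $0$ sends all nearby orbits past it on the same side. Noise of size $\delta^3$ carries some of them across, at the rate $(\delta^3)^{1/8}$. Since $3/8<2/5$, the trap then dominates.

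*Remark* 2. The argument uses two critical points of different orders. It does not decide either question within the quadratic family.

**1.3. Related results.** Li [Li76] proved Ulam's conjecture for piecewise $C^2$ maps with $\inf|f'|>2$. See [BK97] for smaller slopes, and [Mur10] for certain maps with a neutral fixed point. Blank [Bla01] gave a piecewise linear map for which Ulam's scheme misses the natural measure, but that measure is singular.

For smooth interval maps, stochastic stability was proved under expansion hypotheses on the critical orbits in [KK86], [BY92] and [BV96]. Shen [She13] weakened the hypothesis to $\sum_n|Df^n(v)|^{-1}<\infty$ for each critical value $v$. Corollary 2 shows that the existence of an invariant density cannot replace it. Instability is known for piecewise expanding maps with a periodic corner ([Kel82], [BK97]). We know of no earlier smooth, topologically exact example with an invariant density, for either chain.

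Our starting point is an idea of Thunberg [Thu01]. Near a chaotic quadratic map, he uses the parameter to make the critical orbit follow a prescribed repeller for a long time and then return to the critical point. This produces periodic attractors whose measures are close to the measure on the repeller. We steer two critical orbits in this way, and stop just outside the resulting periodic window. Almost invariant intervals were used to build maps with unusual statistics in [Joh87] and [HK90]; see [HY02] for natural measures near a saddle-node. The scheme of Section 4 is that of [AV02]. The new ingredient is the second critical point, which makes the trap important for the random dynamics while it stays negligible for the deterministic one.

## 2. Properties of the set $\mathcal M$

We use the Koebe principle, Mañé's theorem and the standard theory of Markov maps as in [MS93]. We also use the following fact [Mil06, §19]. Suppose both critical orbits of $f\in\Omega$ are finite and neither critical point is periodic. Let $\mathcal P$ be the union of the orbits of the critical values. Then there are $\lambda_f>1$ and an integrable function $w\ge1$ on $I_f$, continuous off $\mathcal P$, with
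$$w(f(x))\,|f'(x)|\ge\lambda_f\,w(x)\qquad\text{if } f(x)\notin\mathcal P. \tag{2.1}$$

**2.1. A first example.**

**Lemma 1.** *$\mathcal M$ is nonempty.*

*Proof.* On the closed parameter rectangle, let $y_-\in(x_*,0)$ and $y_+\in(1,9/8)$ be the other two preimages of $\beta$. The function $f(v_1)-y_-$ is negative for $v_1=x_*$ and positive for $v_1=0$. The function $f(v_0)-y_+$ is negative for $v_0=1$ and positive for $v_0=9/8$. By the Poincaré–Miranda theorem they have a common zero in $\Omega$.

For this map, the points $v_1<y_-<0<\beta<1<y_+<v_0$ define a Markov partition. Its transition graph is irreducible. It contains the cycle $[0,\beta]\to[\beta,1]\to[0,\beta]$ of length two, and the cycle $[v_1,y_-]\to[0,\beta]\to[\beta,1]\to[v_1,y_-]$ of length three, so it is aperiodic. Cylinders shrink by (2.1). Hence $f$ is exact. $\square$

**2.2. Expansion and transversality.** From now until Section 6 we fix $f\in\mathcal M$, and $g$ denotes a map in $\Omega$ close to $f$. An *$\varepsilon$-orbit* is a sequence in the $\varepsilon$-neighborhood of $I_g$ with $|x_{j+1}-g(x_j)|\le\varepsilon$. We write
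$$D(i,j)=\prod_{i\le k<j}|g'(x_k)| .$$

**Lemma 2.** (i) *Each interval $J\subset I_f$ contains a point $x$ with $f^k(x)=0$ for some $k\le C(1+|\log|J||)$.*

(ii) *There is $\kappa_0>0$ such that for each sufficiently small neighborhood $Z$ of $\{0,1\}$ there are $\lambda\in(1,2]$ and $\kappa_Z>0$ with the following property. If $g$ is close enough to $f$, $\varepsilon$ is small enough, and an $\varepsilon$-orbit has $x_0,\dots,x_{k-1}\notin Z$, then $D(0,k)\ge\kappa_Z\lambda^k$. If also $x_k\in Z$, then $D(0,k)\ge\kappa_0\lambda^k$.*

*Proof.* (i) A short interval cannot contain both a critical point and a point of $\mathcal P$. So, while the iterates of $J$ remain short, at most one of them contains a critical point. By (2.1) their $w$-length grows exponentially until they reach a definite length. Exactness finishes the proof.

(ii) For true orbits of $f$, the first estimate is Mañé's theorem and the second follows from (2.1). Cut an $\varepsilon$-orbit into blocks of a fixed large length, depending on $Z$, and a shorter final block. Compare each block with an orbit of $f$, and decrease the constants. $\square$

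Choose $m$ with $f^m(v_a)=\beta$ for $a=0,1$. Let $\zeta_a$ be the inverse branch of $g^m$ from a fixed neighborhood of $\beta_f$ to a neighborhood of $v_a(f)$, and put $z_a(g)=\zeta_a(\beta_g)$.

**Lemma 3.** *The map $g\mapsto\big(v_a(g)-z_a(g)\big)_{a=0,1}$ has invertible derivative at $f$.*

This is a case of Levin's transversality theorem [Lev14]. That theorem concerns the space of polynomials with given critical multiplicities, modulo affine conjugacy, for which our family gives local coordinates. It states that, for critical points $a$ with summable $|Df^k(v_a)|^{-1}$, the covectors
$$\lim_{k\to\infty} \frac{\partial_g\big(g^{k+1}(a)\big)\big|_{g=f}}{Df^k(v_a)}$$
are linearly independent. Here these covectors are the differentials of $v_a-z_a$.

**2.3. Neighborhoods of the critical points.** Let $\psi$ be the inverse of $g|_{[0,1]}$. For $g=f$, the intervals $\psi^j(I_f)$ decrease to an $f$-invariant subinterval of $[0,1]$. By exactness it is the point $\beta$. Also, $\beta$ has a preimage $y\ne\beta$ in the interior of $I_f$, since otherwise $f$ would exchange the two sides of $\beta$.

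Fix small intervals $V_a'\ni a$, and put $V'=V_0'\cup V_1'$. We take them so small that, for $g=f$, the set $V'$ is at positive distance from $\mathcal P$, from the points $\psi^j(y)$, $j\ge0$, and from the intervals $\psi^j(V_1')$, $j\ge1$.

Let $V_a\Subset V_a'$ be the open interval around $a$ whose two endpoints are mapped to $\zeta_a(\psi^j(y))$. Here $j=j(a)$ is fixed, large, and of the appropriate parity. The set $V=V_0\cup V_1$ depends continuously on $g$, and
$$g^k(\partial V)\cap V'=\emptyset\quad(k\ge1),\qquad g^k(\partial V)=\{\beta_g\}\quad(k\text{ large}). \tag{2.2}$$

## 3. Trapping

Let $p$ be a large integer and put
$$\delta=|f'(\beta)|^{-p},\qquad \Delta_1=\delta,\qquad \Delta_0=\delta^2,\qquad N=\lfloor\delta^{-2/5}\rfloor .$$
The constants $C$ and $\kappa$, and those implied by $\lesssim$ and $\asymp$, may depend on $f$ and on choices already made, but never on $p$. Note that $p\asymp\log(1/\delta)$.

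Let $p_1=p$ and $p_0\in\{2p,2p+1\}$. Consider the inverse branches
$$\varphi_a=\zeta_a\circ\psi^{\,p_a-m-1}:V_1'\to\mathbb R$$
of $g^{p_a-1}$. The orbit of $\varphi_a(V_1')$ follows that of $z_a$, lingers at $\beta$, and first meets $V'$ at time $p_a-1$. We choose the parities of $p$ and $p_0$ so that $\varphi_1$ is increasing and $\varphi_0$ is decreasing. For $\|g-f\|\lesssim\delta$, the contraction of $\psi$ at $\beta$ gives
$$|\varphi_a'|\asymp\Delta_a,\qquad |\varphi_a''|+|\varphi_a-z_a|\lesssim\Delta_a,\qquad |\partial_g(\varphi_a-z_a)|\lesssim p\,\delta. \tag{3.1}$$

By Lemma 3, (3.1) and the contraction principle, for each small $s=(s_0,s_1)$ the equations
$$v_a(g)=\varphi_a(1+s_a),\qquad a=0,1,$$
have a solution $g=g_s$. It is continuous in $s$ and satisfies $\|g_s-f\|\lesssim\delta$. This is the steering step.

Let $R$ be the first return map of $g_s$ to $V$. On the return domain $W_a$ containing $a$ it equals $g^{p_a}=\varphi_a^{-1}\circ g$. We write $F=R|_{W_1}$ and $E=R|_{W_0}$. Both maps take values in $V_1$ and have a minimum at the critical point, with $R(a)=1+s_a$. For $x$ near $a$ put
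$$d=|x-a|,\qquad u=d^{\ell_a}/\Delta_a .$$
Then, on $W_a$,
$$R(x)-R(a)\asymp u,\qquad |R'(x)|\asymp u/d. \tag{3.2}$$
Moreover $|W_1|\asymp\delta^{1/2}$ and $|W_0|\asymp\delta^{1/4}$. Fix $K_0$ so large that, for $s_1\ge0$ and $x\in W_1$ with $d\ge K_0\delta$,
$$(F(x)-1)/\delta\ge(d/\delta)^{3/2},\qquad |F'(x)|\ge1. \tag{3.3}$$

Let $b_0$ be the right endpoint of $V_1$. Let $b_{j+1}$ be the preimage of $b_j$ under $F$ to the right of $1$, whenever it exists. Thus $b_1$ is the right endpoint of $W_1$.

**Lemma 4.** *For each large $p$ of the chosen parity, one can choose $s$ and $j_0\lesssim\log p$ so that*
$$1<F(1)<\dots<F^N(1)=b_0,\qquad E(0)=b_{j_0},\qquad K_0\delta\le b_{j_0}-1\lesssim\delta .$$

*Proof.* Let $s_1\in[0,C_0\delta]$, where $C_0>K_0$, and let $s_0$ range over a fixed short interval $[0,t_0]$. By (3.2), the numbers $y_j=(b_j-1)/\delta$ satisfy $y_j\asymp y_{j+1}^2$ while they are large. Hence $\log y_j=2^{-j}\log(1/\delta)+O(1)$, uniformly in $s$. We can therefore choose $j_0\lesssim\log p$, independent of $s$, with $K_0\le y_{j_0}\lesssim1$.

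Extend $F$ continuously to the right of $b_1$ by a translation. The function $F^N(1)-b_0$ is negative for $s_1=0$. It is positive for $s_1=C_0\delta$, by (3.3) and $N\gg\log p$. The function $1+s_0-b_{j_0}$ is negative for $s_0=0$ and positive for $s_0=t_0$. The Poincaré–Miranda theorem gives a common zero. Since $F$ is increasing to the right of $1$, at this zero $F^{N-j}(1)=b_j$ for $0\le j\le N$. $\square$

From now on $g$ is the map given by Lemma 4. Put
$$\delta'=2\varphi_1'(1)/g''(1)\asymp\delta,\qquad S=[1-\delta'/10,\ 1+\delta'/10].$$

**Lemma 5.** *There is $u_1>0$ such that the following holds for $\varepsilon$-orbits with $\varepsilon\lesssim\delta^3$.*

(i) *If $x_0$ is near $a$ and $u\le u_1$, then $x_j\notin V$ for $0<j<p_a$. All but $O(1)$ of these points lie in any prescribed neighborhood of $\beta$, and*
$$x_{p_a}=R(x_0)+O(\varepsilon/\Delta_a).$$

(ii) *If $x_0\in S$, then $x_j\notin S$ for $0<j\le\kappa N$.*

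*Proof.* (i) Along the branch $\varphi_a$, derivatives grow geometrically and have bounded distortion. The errors therefore sum to $O(\varepsilon/\Delta_a)$.

(ii) In the coordinate $y=(x-1)/\delta'$, the map $F$ becomes
$$\tilde F(y)=s_1/\delta'+y^2+O(\delta),$$
with the error measured in $C^2$ on bounded sets. By Lemma 4, $\tilde F(y)-y$ has a positive minimum $\eta$, attained at some $\bar y=1/2+o(1)$. On bounded sets,
$$\eta+\tfrac12(y-\bar y)^2\le\tilde F(y)-y\le\eta+2(y-\bar y)^2 .$$
The left inequality and (3.3) give $N\lesssim\eta^{-1/2}+\log p$. Hence $\eta\lesssim N^{-2}$ and $s_1/\delta'=1/4+o(1)$.

By (i), successive returns of the $\varepsilon$-orbit satisfy $y_{i+1}=\tilde F(y_i)+O(\delta)$, and $\delta\ll N^{-2}$. If $|y_0|\le1/10$, then $1/5\le y_1\le\bar y$. The right inequality and the monotonicity of $\tilde F$ on $y>0$ now give, by induction,
$$1/5\le y_i\le\bar y+CiN^{-2}\qquad(1\le i\le\kappa N).$$
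None of these returns lies in $S$. $\square$

## 4. Proof of Theorem B (i)

We construct an induced Markov map $G=g^\tau$ on $V$. Put $W=W_0\cup W_1$ and $X=(b_1,b_0)$. Outside $W$ let $G=R$. By Lemma 4, every $x\in W$, apart from finitely many, has a first $j\ge1$ with $R^j(x)\in X$. For such $x$ let $G(x)=R^{j+1}(x)$. For the map $f$ itself, we take $W=\emptyset$ and $G=R$.

*Distortion.* Let $J\ne W_0,W_1$ be a return domain, with return time $k$ and image in $V_a$. Pull $V_a'$ back along its orbit. By (2.2) no pullback contains a point of $\partial V$. So the intermediate pullbacks are disjoint from $V$, and the last one, $J'\supset J$, lies in $V$.

We claim that $J'$ contains no endpoint of $W_b$, $b=0,1$. Such an endpoint is in $V'$ at a positive time only at time $p_b$. So $J'$ would have to be the pullback of $V_1'$ by $\varphi_b^{-1}\circ g$, and this would force $J=W_b$.

Thus $g^k:J'\to V_a'$ is a diffeomorphism, and $J'\subset X$ if $J\subset X$. The critical orbits do not enter $X$, so further pullbacks by $F$ and $E$ are diffeomorphic as well. Every branch of every iterate of $G$ therefore maps onto some $V_a$, and extends to a diffeomorphism onto $V_a'$ from a subinterval of $V$. The Koebe principle gives shrinking cylinders and distortion bounds independent of $p$. It also gives $|DG|\gtrsim1$.

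*Return times.* The set of points that avoid $V$ for $k$ steps has measure $\lesssim\theta^k$, with $\theta<1$ independent of $p$. Indeed, by Lemma 2 (ii), its components are mapped with bounded distortion onto intervals of definite length, and a fixed portion of each such interval enters $V$ within a bounded time. A set of measure $t$ has preimage under $g$ of measure $\lesssim t^{1/8}$. After increasing $\theta$ we get
$$|\{x\in V\setminus W:\tau(x)>k\}|\lesssim\theta^k. \tag{4.1}$$

On $W$ write $\tau=\tau_1+\tau_2$, where $\tau_1$ is the time needed to reach $X$. Then $\tau_1\lesssim pN$ on $W_1$, and $\tau_1\lesssim p\log p$ on $W_0$. We have $F'\gtrsim1$ on $[F(1),b_1]$ and $F'\ge1$ on $[E(0),b_1]$. So (4.1) gives
$$|\{x\in W_1:\tau_2>k\}|\lesssim N(C^N\theta^k)^{1/8},\qquad |\{x\in W_0:\tau_2>k\}|\lesssim\theta^{k/8}\log p .$$
Use the first bound for $k\ge C'N$, with $C'$ large, and the second for $k\ge p$. For smaller $k$ use the bound $|W_a|$. We obtain
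$$\int_W\tau\,dx\lesssim pN\delta^{1/2}+p(\log p)\delta^{1/4}+o(1)\longrightarrow0. \tag{4.2}$$

*The map $g$ belongs to $\mathcal M$.* By (2.2) and Lemma 4, the orbits of both critical values land on $\beta_g$ and avoid the critical points. Every subinterval of $I_g$ contains an interval that is mapped onto some $V_a$, since cylinders shrink and cover almost every point. By exactness of $f$, a fixed iterate of $V_a$ contains a neighborhood of $[0,1]$, and this persists for $g$. The next iterate is $I_g$. So $g$ is exact.

*Convergence.* Every branch of the return map of $f$ has a continuation for $g$, with the same return time, which converges to it as $p\to\infty$. These include branches from $V_0$ onto $V_1$ and from $V_1$ onto $V_0$. Hence $G$ has a unique invariant probability density $h_g$. It is ergodic, and it is uniformly Lipschitz and bounded away from $0$ and $\infty$.

Finitely many of these branches cover all but an arbitrarily small part of $V$. So every limit of $h_g$ is invariant for the return map of $f$, and therefore $h_g\to h_f$. We have
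$$\rho_g\,dx=\frac{\sum_{j\ge0}g^j_*\big(h_g\mathbf 1_{\{\tau>j\}}\,dx\big)}{\int\tau h_g},\qquad \chi(g)=\frac{\int\log|DG|\,h_g}{\int\tau h_g}.$$
The contribution of each continued branch to the first formula converges in $L^1$. By (4.1) and (4.2), the mass contributed by all but finitely many branches is uniformly small. Hence $\rho_g\to\rho_f$ in $L^1$.

Fatou's lemma gives $\liminf\chi(g)\ge\chi(f)$. The opposite inequality holds because
$$\int\log|g'|\,\rho=\inf_{M}\int\max(\log|g'|,-M)\,\rho \tag{4.3}$$
is upper semicontinuous in $(g,\rho)\in\Omega\times L^1$. This proves part (i).

## 5. Proof of Theorem B (ii)

We treat both chains together, with $\varepsilon=|I_g|/n$. Each step applies $g$, and then replaces the resulting point $x$ by a uniformly distributed point of an interval $U(x)\ni x$. This interval has length $\varepsilon$ or $2\varepsilon$ and lies in $[x-\varepsilon,x+\varepsilon]$. The density of the replacement step is symmetric in its two arguments. Sample paths are $\varepsilon$-orbits.

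The point $g(v_0)$ stays away from the endpoints of $I_g$ as $p\to\infty$. So among a bounded number of consecutive integers $n$ there is one for which $g(v_0)$ lies in the middle half of its cell. We choose such an $n$ with
$$C_1\delta^3\le\varepsilon\le2C_1\delta^3,$$
where $C_1$ will be fixed in Lemma 7.

**5.1. Reaching the trap.** We say that an interval $J$ *has weight $M$* at a given time if the law of the chain at that time dominates $M$ times normalized Lebesgue measure on $J$.

**Lemma 6.** *Let $J_j=g^j(J)$, and suppose that*
$$\sum_{j=0}^{k-1}\frac{|J_j|}{\operatorname{dist}(J_j,\{0,1\})}\le A,\qquad\sum_{j=1}^k\Big(\frac{\varepsilon}{|J_j|}\Big)^{1/2}\le A .$$
*If $J$ has weight $M$, then $k$ steps later the middle half of $J_k$ has weight $\kappa(A)M$, where $\kappa(A)>0$.*

*Proof.* The first sum shows that the oscillations of $\log|g'|$ on the intervals $J_j$ have sum at most $CA$.

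Suppose a density is at least $h$ on an interval. By symmetry, after the replacement step it is at least $h$ at points lying at distance $\varepsilon$ or more from the complement. For $\theta<1$, it is at least $\theta h/2$ at distance $\theta\varepsilon$ or more.

At step $j$, discard a piece of length $\theta_j\varepsilon$ from each end of the current interval, where
$$\theta_j=\min\{1,\ \kappa_1(|J_j|/\varepsilon)^{1/2}\}.$$
The images of all discarded pieces fill a fraction $\lesssim e^{CA}\kappa_1A$ of $J_k$. This is below $1/4$ for small $\kappa_1=\kappa_1(A)$. At most $A/\kappa_1$ of the numbers $\theta_j$ are less than $1$, and these are at least $\kappa_1/A$. On the middle half of $J_k$ the final density is therefore at least a constant times
$$\frac{M}{|J|\prod_{j<k}\max_{J_j}|g'|}\ \ge\ e^{-CA}\frac{M}{|J_k|}.\qquad\square$$

**Lemma 7.** *If $C_1$ is large enough, there is $r\asymp\delta^{3/8}$ such that the chain started at any point of $[-r,r]$ is in $S$ at time $p_0$ with probability $\gtrsim1$.*

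*Proof.* Fix a small $\theta>0$, and choose $r\asymp\varepsilon^{1/8}$ so that $g([-r,r])$ lies within $\theta\varepsilon$ of $v_0$. With probability at least $\theta/2$, the point $x_1$ is within $2\theta\varepsilon$ of $v_0$. Then $g(x_1)$ is within $\varepsilon/8$ of $g(v_0)$. By the choice of $n$, the interval
$$J=[g(v_0)-\varepsilon/4,\ g(v_0)+\varepsilon/4]$$
has weight $\gtrsim1$ at time $2$.

The iterates of $J$ grow geometrically along the branch $\varphi_0$, so Lemma 6 applies. The interval $g^{p_0-2}(J)$ has length $\asymp\varepsilon/\delta^2\asymp C_1\delta$, with constants independent of $C_1$. It is almost centred at $E(0)=1+O(\delta)$. For large $C_1$ its middle half contains $S$, and $|S|\asymp\delta$. $\square$

**Lemma 8.** *Let $J$ be an interval of weight $\gtrsim1$, at distance $d$ from the nearest critical point $a$, with $p^{-4}d\le|J|\le d$. If $a=1$, assume that $d\ge K_0\delta$. If $a=0$, assume that $d\gtrsim\delta^{3/8}$ and $|g(J)|\gtrsim\varepsilon$. Then the chain visits $S$ within $O(p\log p)$ further steps with probability at least $p^{-C}\delta^{3/8}$.*

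*Proof.* We first find an interval whose length and weight are both at least $p^{-C}$. Note that an interval at distance $d\ge\delta$ from $1$, of length at least $p^{-C}d$, has an image of length $\gtrsim p^{-C}\delta^2\gg\varepsilon$.

Suppose that $u=d^{\ell_a}/\Delta_a$ is small. Apply Lemma 6 along the branch $\varphi_a$, up to time $p_a$. By (3.2), we obtain an interval to the right of $1$, at distance $d'\asymp u$ from it, of length $\gtrsim d'|J|/d$. We shorten it by a bounded factor, if necessary, so that its length is at most $d'$. If $a=0$, then $d'\ge K_0\delta$ by Lemma 4. If $a=1$, then $d'/\delta\ge(d/\delta)^{3/2}$ by (3.3).

We may repeat this step, each time losing a bounded factor in weight and in relative length. After $O(\log p)$ repetitions we reach an interval, again called $J$, with $u\gtrsim1$, $|J|\ge p^{-C}d$ and weight at least $p^{-C}$.

If now $d$ is not small, this interval will do. Otherwise, $g(J)$ has length at least $p^{-C}d^{\ell_a}$ and lies within $O(d^{\ell_a})$ of $z_a$. We apply Lemma 6 along the orbit of $z_a$ until the derivative is a small constant times $d^{-\ell_a}$. This gives the required interval.

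By Lemma 2 (i), the middle third of this interval contains a point $z$ with $f^k(z)=0$ and $k\lesssim\log p$. Since $\|g-f\|+\varepsilon\lesssim\delta$, every $\varepsilon$-orbit starting within $p^{-C'}r$ of $z$ is in $[-r,r]$ at time $k$, provided $C'$ is large. The chain therefore reaches $[-r,r]$ with probability at least $p^{-C}r$. Lemma 7 completes the proof. $\square$

**5.2. Expansion along random orbits.** Fix a small neighborhood $B$ of $\beta_f$, disjoint from $V'$, on which $|g'|$ is bounded below by a constant greater than $1$. We must show that the stationary measures of the complement of $B$ tend to zero. For an $\varepsilon$-orbit let
$$\sigma(k)=\#\{0\le j<k:x_j\notin B\}.$$
For a large constant $K$ put
$$T=(1-K\delta,\ 1+K\delta)\cup(-\delta^{3/8},\ \delta^{3/8}).$$

**Lemma 9.** *There is $\lambda>1$, independent of $K$, such that if $K$ is large and $x_0,\dots,x_k\notin T$, then $D(0,k)\ge\delta^5\lambda^{\sigma(k)}$.*

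*Proof.* Let $Z=Z_0\cup Z_1\subset V$ be a small neighborhood of the critical points, and take $\lambda$ from Lemma 2 (ii). Consider first an excursion with $x_0\in Z_a$ whose next visit to $Z$ is $x_k$. Define $d$ and $u$ from $x_0$. Since $x_0\notin T$, we have $u\ge\delta$.

The point $x_1$ lies within $O(d^{\ell_a}+\Delta_a)$ of $z_a$. After $m$ more steps the orbit enters $B$, and it stays there at least until $D(1,\cdot)\gtrsim(d^{\ell_a}+\Delta_a)^{-1}$. Applying Lemma 2 (ii) to the rest of the excursion gives
$$D(0,k)\ge\kappa\,\frac{\min(u,1)}{d}\,\lambda^{\sigma(k)}, \tag{5.1}$$
where $\kappa$ is independent of $Z$ and $K$.

Put $H(x)=|x-1|^{-7/8}$ on $Z_1$ and $H=1$ on $Z_0$. We claim that
$$D(0,k)\,H(x_k)/H(x_0)\ge\lambda^{\sigma(k)}. \tag{5.2}$$
By Lemma 5 (i) there is $u_Z\in(0,1)$ such that $u<u_Z$ implies $k=p_a$, $x_k\in Z_1$ and $|x_k-1|\lesssim u$. We divide the left side of (5.2) by $\lambda^{\sigma(k)}$ and estimate the quotient using (5.1).

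- If $u\ge1$, it is at least $\kappa d^{-1/8}$. This exceeds $1$ if $Z$ is small. We now fix $Z$.
- If $u_Z\le u<1$, it is at least $\kappa u_Zd^{-1/8}$, and $d\le\delta^{1/4}$.
- If $u<u_Z$ and $a=1$, it is $\gtrsim(u/d)^{1/8}\ge K^{1/8}$.
- If $u<u_Z$ and $a=0$, it is $\gtrsim u^{1/8}/d=\delta^{-1/4}$.

This proves (5.2) for large $K$ and $p$.

For a general orbit, multiply (5.2) over the complete excursions, and apply Lemma 2 (ii) to the initial and final pieces. Outside $T$ we have $1\le H\le\delta^{-7/8}$. The derivative at the last visit to $Z$ is $\gtrsim\delta^{21/8}$. The total loss is therefore less than $\delta^{-5}$. $\square$

Call a point *good* if the chain started there visits $S$ within $p^3$ steps with probability at least $\delta^{0.39}$.

**Lemma 10.** *For suitable constants $K$ and $C_2$, every $\varepsilon$-orbit $x_0,\dots,x_L$ that avoids $T$ and has $\sigma(L)\ge C_2p$ contains a good point.*

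*Proof.* Choose $t\in[0,L]$ minimizing $D(0,t)\lambda^{-\sigma(t)/2}$. The minimum is at most $1$, so Lemma 9 gives $\sigma(t)\lesssim p$. Moreover
$$D(t,j)\ge\lambda^{(\sigma(j)-\sigma(t))/2}\qquad(t\le j\le L).$$
We show that $x_t$ is good. Write
$$\tilde x_j=x_{t+1+j},\qquad D_j=D(t+1,\,t+1+j),\qquad d_j=\operatorname{dist}(\tilde x_j,\{0,1\}).$$
While $\sigma$ is constant the orbit lies in $B$, where $D_j$ increases geometrically. Hence
$$\sum_jD_j^{-1/2}\lesssim1, \tag{5.3}$$
with a constant independent of $K$.

Let $k$ be the first index with $\varepsilon D_k\ge p^{-3}d_k$. For large $C_2$ this index exists and $t+k+2\le L$. Before time $k$, the function $\sigma$ takes $O(p)$ values, each for $O(p)$ steps. So $k\lesssim p^2$.

Start the chain at $x_t$. After one step, some interval $J$ of length $\varepsilon$, within $2\varepsilon$ of $\tilde x_0$, has weight at least $1/2$. By induction on $j\le k$, the interval $g^j(J)$ has length $\asymp\varepsilon D_j$ and lies within $O(\varepsilon D_j)$ of $\tilde x_j$. Indeed, each step before time $k$ has distortion $1+O(p^{-3})$, and the accumulated errors are $\lesssim\varepsilon D_j\sum_iD_i^{-1}$. By (5.3) and Lemma 6, the middle half of $g^k(J)$ has weight $\gtrsim1$.

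This middle half contains an interval $J'$ of length $\asymp\varepsilon D_k$, whose distance $d$ from the critical points satisfies
$$d\asymp\max(\varepsilon D_k,\ d_k),\qquad p^{-3}d\lesssim|J'|\le d .$$
The implied constants are independent of $K$. If $J'$ is near $1$, then $d\gtrsim K\delta$, and we fix $K$ so large that $d\ge K_0\delta$. If $J'$ is near $0$, then $d\gtrsim\delta^{3/8}$ and
$$|g(J')|\gtrsim\varepsilon D_kd_k^7\asymp\varepsilon D_{k+1}\gtrsim\varepsilon .$$
So Lemma 8 applies. The total time is $O(p^2)$, and $p^{-C}\delta^{3/8}\ge\delta^{0.39}$ for large $p$. $\square$

**5.3. The stationary measures.** Let $\pi$ be stationary for either chain. By Lemma 5 (ii), $\pi(S)\lesssim1/N$. Counting visits to $S$ during $p^3$ steps of the stationary chain gives
$$\pi(\text{good points})\le\delta^{-0.39}(p^3+1)\,\pi(S)\lesssim p^3\delta^{0.01}.$$
With probability tending to $1$, a stationary path of length $p^2$ therefore contains no good point. We estimate $\sigma(p^2)$ on such a path.

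By Lemma 5 (i), a visit to $T$ is itself within $O(\delta)$ of $1$, or is followed by such a visit $p_0$ steps later. Distances to $1$ at the subsequent returns, measured in units of $\delta$, grow at most like $y\mapsto C(1+y^2)$. The orbit thus makes at least $\kappa\log p$ consecutive loops of length $p$, each with $O(1)$ steps outside $B$. Consequently every visit to $T$ begins a time block of length $p\lfloor\kappa\log p\rfloor$ containing only $O(\log p)$ steps outside $B$.

Select such blocks successively, each beginning at the first visit to $T$ not yet covered. There are $O(p/\log p)$ of them. The gaps avoid $T$, so by Lemma 10 each gap has $O(p)$ steps outside $B$. Hence
$$\sigma(p^2)\lesssim p^2/\log p .$$
By stationarity, the $\pi$-measure of the complement of $B$ is the expectation of $\sigma(p^2)/p^2$, and this tends to $0$. The choices of $g$ and $n$ did not depend on $B$. This proves part (ii), and with it Theorem B.

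## 6. Proof of Theorem A

Let $\mathcal X$ be the closure of
$$\{(f,\rho_f,\chi(f)):f\in\mathcal M\}$$
in $\Omega\times L^1(\mathbb R)\times(0,\infty)$. It is completely metrizable, and it is nonempty by Lemma 1. If $(f,\rho,t)\in\mathcal X$, then $\rho$ is an $f$-invariant probability density on $I_f$. By (4.3), $\int\log|f'|\,\rho\ge t>0$.

For $j\ge1$ consider the following conditions on $(f,\rho,t)$.

(a) Each of the $j$ equal subintervals of $I_f$ has an iterate whose interior contains $[0,1]$.

(b) For some $\theta>0$, $|\{x\in I_f:\rho(x)<\theta\}|<1/j$.

(c) For each monomial $\phi$ of degree at most $j$ there is $k$ with
$$\int\Big|\frac1k\sum_{i<k}\phi\circ f^i-\int\phi\rho\Big|\,\rho<\frac1j .$$

(d) For some $n>j$, the closed $|I_f|/n$-neighborhood of $I_f$ lies in $(x_*,9/8)$, and all Ulam measures of order $n$ and all stationary measures for additive noise of level $|I_f|/n$ give mass greater than $1-1/j$ to $(\beta_f-1/j,\ \beta_f+1/j)$.

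Conditions (a), (b) and (c) are open. They are dense because they hold for every $f\in\mathcal M$.

Condition (d) is open as well. For fixed $n$, Ulam's matrix and the additive transition kernel depend continuously on $f$, so limits of stationary measures are stationary. It is dense by Theorem B.

By Baire's theorem, a dense subset of $\mathcal X$ satisfies all four conditions for every $j$. Take a point $(f,\rho,t)$ in this subset, and let $\mu=\rho\,dx$.

By (a), $f$ is topologically exact. Exactness excludes periodic orbits that attract from one or both sides. Since the Schwarzian derivative is negative, all periodic orbits in $I_f$ are therefore repelling.

By (b), $\mu$ is equivalent to Lebesgue measure on $I_f$. By (c), the conditional expectation of each monomial on the invariant $\sigma$-algebra is constant, so $\mu$ is ergodic. Its Lyapunov exponent is at least $t>0$.

Finally, (d) supplies the integers $n_k$ in (iii) and (iv). The density of our subset in $\mathcal X$ gives the last assertion of the theorem. $\square$

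## References

[AV02] J. F. Alves and M. Viana, *Statistical stability for robust classes of maps with non-uniform expansion*, Ergodic Theory Dynam. Systems **22** (2002), 1–32.

[BK97] M. Blank and G. Keller, *Stochastic stability versus localization in one-dimensional chaotic dynamical systems*, Nonlinearity **10** (1997), 81–107.

[Bla01] M. Blank, *Perron–Frobenius spectrum for random maps and its approximation*, Mosc. Math. J. **1** (2001), 315–344.

[BV96] V. Baladi and M. Viana, *Strong stochastic stability and rate of mixing for unimodal maps*, Ann. Sci. École Norm. Sup. (4) **29** (1996), 483–517.

[BY92] M. Benedicks and L.-S. Young, *Absolutely continuous invariant measures and random perturbations for certain one-dimensional maps*, Ergodic Theory Dynam. Systems **12** (1992), 13–37.

[HK90] F. Hofbauer and G. Keller, *Quadratic maps without asymptotic measure*, Comm. Math. Phys. **127** (1990), 319–337.

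[HY02] A. J. Homburg and T. Young, *Intermittency in families of unimodal maps*, Ergodic Theory Dynam. Systems **22** (2002), 203–225.

[Joh87] S. D. Johnson, *Singular measures without restrictive intervals*, Comm. Math. Phys. **110** (1987), 185–190.

[Kel82] G. Keller, *Stochastic stability in some chaotic dynamical systems*, Monatsh. Math. **94** (1982), 313–333.

[Kif88] Yu. Kifer, *Random perturbations of dynamical systems*, Birkhäuser, Boston, 1988.

[KK86] A. Katok and Yu. Kifer, *Random perturbations of transformations of an interval*, J. Analyse Math. **47** (1986), 193–237.

[Lev14] G. Levin, *Perturbations of weakly expanding critical orbits*, Frontiers in Complex Dynamics, Princeton Univ. Press, 2014, pp. 163–196.

[Li76] T.-Y. Li, *Finite approximation for the Frobenius–Perron operator. A solution to Ulam's conjecture*, J. Approx. Theory **17** (1976), 177–186.

[Mil06] J. Milnor, *Dynamics in one complex variable*, 3rd ed., Princeton Univ. Press, 2006.

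[MS93] W. de Melo and S. van Strien, *One-dimensional dynamics*, Springer-Verlag, Berlin, 1993.

[Mur10] R. Murray, *Ulam's method for some non-uniformly expanding maps*, Discrete Contin. Dyn. Syst. **26** (2010), 1007–1018.

[She13] W. Shen, *On stochastic stability of non-uniformly expanding interval maps*, Proc. London Math. Soc. (3) **107** (2013), 1091–1134.

[Thu01] H. Thunberg, *Unfolding of chaotic unimodal maps and the parameter dependence of natural measures*, Nonlinearity **14** (2001), 323–337. Preprint version: *Unfolding of chaotic quadratic maps — parameter dependence of natural measures*, arXiv, 1998.

[Ula60] S. M. Ulam, *A collection of mathematical problems*, Interscience, New York, 1960.
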